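\documentclass{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}^r_A}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\sinc}{sinc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Optimal estimation of integrated volatility under\\ microstructure noise and infinite variation jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
High-frequency prices carry both microstructure noise and jumps, and the jumps may have infinite variation. Jacod and Rei\ss{} measured the difficulty caused by jumps through the class of It\^o semimartingales whose drift, volatility and jump activity of order $r$ are bounded. In the presence of noise, the optimal rate for the integrated volatility has been known at best up to logarithmic factors. We determine it under Gaussian noise of known variance, for every $r\in[1,2)$ other than $3/2$, with no regularity assumption on the volatility or the jumps. The rate has a phase transition. For $r<3/2$ it is $(\log n/\sqrt n)^{1-r/2}$, and thresholding attains it. For $r>3/2$ it is $(\sqrt n\log n)^{-(1-r/2)}$, so the whole class is no harder than its L\'evy subclass. The faster rate comes from treating jumps as mean shifts in Gaussian noise and deconvolving the empirical characteristic function on many time scales at once. For $r<3/2$ we show that this gain is impossible, by hiding jumps in the volatility of a continuous martingale.
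\end{abstract}

\section{Introduction}

Suppose we observe
\begin{equation}\label{model}
Y_i=X_{i/n}+\tau\varepsilon_i,\qquad i=0,1,\dots,n,
\end{equation}
where $X$ is an It\^o semimartingale on a filtered probability space, $\tau>0$ is known, and the $\varepsilon_i$ are independent $N(0,1)$ variables, independent of the filtration. The characteristics of $X$, relative to the truncation $x\one_{\{|x|\le1\}}$, are $b_t\,dt$, $c_t\,dt$ and $F_t(dx)\,dt$. The target is the integrated volatility $C_1=\int_0^1c_t\,dt$. Following Jacod and Rei\ss{} \cite{JR}, let $\cS$ be the class of all It\^o semimartingales with
\begin{equation}\label{class}
|b_t|+c_t+\int(|x|^r\wedge1)\,F_t(dx)\le A\qquad\text{for all }t.
\end{equation}
We take $r\in[1,2)$, the range in which jumps affect the rate of estimation. Nothing else is assumed. In particular, $c_t$ and $F_t$ may react to the past of $X$ in an arbitrary way.

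The problem belongs to high-frequency econometrics. The idea which solves it comes from work on mean shift contamination, so we review both.

\subsection{High-frequency econometrics}

Without jumps, the optimal rate in (\ref{model}) is $n^{-1/4}$ \cite{GJ,Reiss}. It is attained by multiscale estimators \cite{Zhang} and by pre-averaging \cite{JLMPV}.

Without noise, jumps are usually removed by thresholding \cite{Mancini}. Jacod and Rei\ss{} \cite{JR} showed for $r>1$ that no estimator converges faster than $(n\log n)^{-(1-r/2)}$ over $\cS$. They attained this rate over the L\'evy processes in $\cS$ by using the empirical characteristic function. In their Remark 3.4 they asked whether the spectral approach gives the same rate over all of $\cS$. Liu \cite{Liu} has recently addressed this noise-free question with a lower bound whose construction reacts to the price.

Less is known when noise and jumps occur together. Jing, Liu and Kong \cite{JLK} combined pre-averaging with thresholding. Jacod and Todorov \cite{JT14,JT18} removed the bias due to infinite variation jumps, first without and then with noise, when the small jumps resemble those of a stable process. This structure is absent from (\ref{class}). The closest work is that of Bull \cite{Bull}, who applied local characteristic functions to pre-averaged data under smoothness assumptions on the characteristics. In his bounds for the volatility, the jumps contribute the term $n^{-(2-r)/4}$, and the upper and lower bounds agree up to logarithmic factors.

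To our knowledge, the exact rate in (\ref{model}) has not been determined, either over $\cS$ or over its L\'evy subclass. In particular, the noisy version of the question of Jacod and Rei\ss{} is open: is $\cS$ harder than its L\'evy subclass?

\subsection{Mean shift contamination}

Kotekal and Gao \cite{KG} estimate the location and scale of a Gaussian sample in which a minority of the means are shifted by arbitrary amounts. Their rates improve on those of Huber's model by logarithmic factors. The reason is that the outliers also carry Gaussian noise. If $Y\sim N(x,v^2)$, then
\begin{equation}\label{deconv}
E\,e^{\ii uY+u^2v^2/2}=e^{\ii ux}.
\end{equation}
Thus the noise can be removed exactly, at a cost polynomial in $n$, for frequencies up to order $\sqrt{\log n}/v$. Once it is removed, any shift enters only through a number of modulus one. Earlier uses of (\ref{deconv}) for null estimation, under further assumptions, include \cite{CJ,CCNT}.

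In (\ref{model}) it is tempting to let the Brownian part of $X$ play the role of the Gaussian noise, as the spectral estimators above do. Over $\cS$ this fails. The continuous part of $X$ need not be Gaussian, and the jumps need not be independent of it. The microstructure noise, however, is Gaussian and independent of everything else. Given $X$, the data form an exact mean shift model. We apply the idea of \cite{KG} to this noise alone.

\subsection{Main contribution}

We show that the minimax rate for estimating $C_1$ over $\cS$ in absolute error is
\begin{equation}\label{rate}
\epsilon^*(n)\asymp
\begin{cases}
\left(\dfrac{\log n}{\sqrt n}\right)^{1-r/2}&\textit{if }1\le r<\frac32,\\[3mm]
\left(\dfrac{1}{\sqrt n\,\log n}\right)^{1-r/2}&\textit{if }\frac32<r<2.
\end{cases}
\end{equation}
The upper bounds (Theorems \ref{thm:fourier} and \ref{thm:threshold}) hold in expectation. The lower bounds (Theorems \ref{thm:levy} and \ref{thm:rough}) hold with constant probability, and the first of them uses only L\'evy processes. Hence the noisy version of the question of Jacod and Rei\ss{} has two answers. The class $\cS$ is no harder than its L\'evy subclass when $r>3/2$. When $r<3/2$, the rate on the second line of (\ref{rate}) cannot be attained over $\cS$. The single value $r=3/2$ is not settled here. Our bounds place its rate between the two expressions in (\ref{rate}).

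\begin{remark}[The origin of $3/2$]\label{rem:32}
Pre-averaging leaves about $N=\sqrt n$ effective observations, and the jumps cause a bias of about $p=N^{-(1-r/2)}$. To tell a jump from a fast continuous move, one must look at windows shorter than the pre-averaging scale, where the noise dominates. Suppressing the continuous part to accuracy $p$ in this way raises the stochastic error from $N^{-1/2}$ to about $N^{-1/2}/p$. This is below $p$ exactly when $r>3/2$. The same balance appears in the lower bound.
\end{remark}

\begin{remark}[Relation to earlier methods]
The deconvolution (\ref{deconv}), and the matching of characteristic functions on an interval in Theorem \ref{thm:levy}, follow \cite{KG,JR}. Hermite estimators of monomials, cloning of Gaussian samples and priors with matching moments are standard in functional estimation \cite{LNS,CL}. The estimator in Theorem \ref{thm:threshold} is a smooth variant of that in \cite{JLK}. The new ingredients are the deconvolution across scales in Lemma \ref{lem:scales} and the construction behind Theorem \ref{thm:rough}.
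\end{remark}

\subsection{Notation}

Throughout,
\[
\gamma=1-r/2,\qquad N=\lfloor\sqrt n\rfloor,\qquad \Lambda=\log N,\qquad p=N^{-\gamma},
\]
and $n$ is sufficiently large depending on $(r,A,\tau)$. The positive constants $K$ and $c$, and those hidden in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $(r,A,\tau)$ and may change from line to line. All tuning constants are fixed as functions of $(r,A,\tau)$. We write $\ii$ for the imaginary unit, $\sinc y=\sin(y)/y$, $\He_k$ for the monic Hermite polynomials, and $\|\cdot\|_q$ for the $L^q$ norm of a random variable. Conditioning on $X$ means conditioning on its whole filtration.

\section{A Fourier-based estimator}\label{sec:fourier}

In this section we construct an estimator for $r>3/2$. We begin with pre-averaging, which is also used in Section \ref{sec:threshold}.

For a weight $g:\{1,\dots,n\}\to\R$, extended by $g(0)=g(n+1)=0$, put
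\[
X(g)=\sqrt N\sum_{i=1}^ng(i)(X_{i/n}-X_{(i-1)/n}),\qquad Y(g)=\sqrt N\sum_{i=1}^ng(i)(Y_i-Y_{i-1}).
\]
Given $X$, the variable $Y(g)$ is $N(X(g),v(g)^2)$, where $v(g)^2=N\tau^2\sum_{i=0}^n(g(i+1)-g(i))^2$. Let $\bar g(t)=1\wedge(2-|t|)_+$. For a center $j\in\mathcal J=\{2N,\dots,n-2N\}$ and a width $s\in[1/N,1]$, define
\[
g_{j,s}(i)=\bar g\Big(\frac{i-j}{sN}\Big),\qquad G_s=\sum_{i\in\mathbb Z}\bar g\Big(\frac{i}{sN}\Big)^2\asymp sN.
\]
This window has at most $5sN$ nonzero entries, and $v(g_{j,s})\lesssim s^{-1/2}$. If $V$ is a nondecreasing process with $V_0=0$ and $dV_t/dt\le A$, then
\begin{equation}\label{tiling}
\frac1{G_s}\sum_{j\in\mathcal J}\sum_ig_{j,s}(i)^2(V_{i/n}-V_{(i-1)/n})=V_1+O(1/N).
\end{equation}

Now suppose $r>3/2$, so that $\gamma<1/4$. Fix an integer $m\ge4$ large enough that the width $w$ defined below satisfies the stated inequality:
\begin{equation}\label{mw}
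w^{m-1/4}=p,\qquad N^{-1/2}\le p^2w^3.
\end{equation}
For a small constant $a>0$, set
\[
U=a^2\sqrt\Lambda,\qquad J=\lceil(\log\Lambda)^2\rceil,\qquad R=\Lambda^2.
\]
Note that $4^J=N^{o(1)}$, while $2^{-J}$ is smaller than every fixed power of $1/\Lambda$.

Without noise, we would take the short pre-average $D=X(g_{j,w})$ and use $D^2$ multiplied by the weight
\begin{equation}\label{ideal}
1-(1-\sinc(UD))^m=1-(UD)^{2m}\chi(UD),\qquad \chi(y)=\Big(\frac{1-\sinc y}{y^2}\Big)^m.
\end{equation}
This weight is very close to one when the window has no jump, and it suppresses jumps larger than $1/U$. The resulting bias has the desired order $pU^{r-2}$. The function $\chi$ is band-limited. Indeed, $\chi(y)=\int e^{\ii uy}\mu(du)$, where $\mu$ is the $m$-fold convolution of the measure $\frac14(1-|u|)_+^2\,du$. So $\mu$ is symmetric, is supported on $[-m,m]$, and has mass at most one.

The monomials in (\ref{ideal}) have unbiased Hermite estimators. The difficulty is the factor $\chi(UD)$. On a window of width $s$, applying (\ref{deconv}) at frequency $U$ costs $\exp(KU^2/s)$, which is affordable only for $s\asymp1$. At that width the continuous part blurs a jump by an amount of order one, far more than $1/U$.

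We get around this by passing from long windows to short ones in steps. The differences
\[
d_{j,l}=g_{j,4^{-l}}-g_{j,4^{-(l-1)}},\qquad l=1,\dots,J,
\]
vanish near $j$. They do not see a jump at the center, however large it is, so $X(d_{j,l})$ stays in a short range. On a short range, a high frequency can be replaced by a combination of low ones. Put
\[
k_l=J+\lceil a\Lambda2^{-l}\rceil,\qquad M_l=4^lk_l,\qquad P_l(z)=\sum_{k=0}^{k_l-1}\binom{M_l}{k}\big(e^{\ii z/M_l}-1\big)^k,
\]
and define the real number
\begin{equation}\label{T}
T_j=\int e^{\ii uUX(g_{j,1})}\prod_{l=1}^JP_l\big(uUX(d_{j,l})\big)\,\mu(du).
\end{equation}

\begin{lemma}\label{lem:scales}
Fix $K_0>0$. If $a$ is small enough depending on $(K_0,m,\tau)$, then the following hold.
\begin{enumerate}
\item[(i)] There is a nonrandom signed measure $\nu_j$, on weights $f$ vanishing where $|i-j|\ge2N$, such that
\[
T_j=\int e^{\ii X(f)}\,\nu_j(df),\qquad \int e^{2v(f)^2}\,|\nu_j|(df)\le N^{9a}.
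\]
\item[(ii)] If $|X(d_{j,l})|\le3K_0\sqrt\Lambda\,2^{-l}$ for $l=1,\dots,J$, then $|T_j-\chi(UX(g_{j,4^{-J}}))|\le2Je^{-J}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $P_l(z)$ is a real linear combination of the functions $e^{\ii\theta z}$ with $0\le\theta\le k_l/M_l=4^{-l}$. The absolute values of its coefficients sum to at most
\[
\sum_{k<k_l}\frac{(2M_l)^k}{k!}\le\Big(\frac{2M_l}{k_l}\Big)^{k_l}e^{k_l}\le e^{4lk_l}.
\]
Expanding (\ref{T}) gives a measure $\nu_j$ of total variation at most $\exp(\sum_l4lk_l)\le\exp(8a\Lambda+2(J+1)^3)$. It is carried by weights $f=uU(g_{j,1}+\sum_l\theta_ld_{j,l})$ with $|u|\le m$ and $0\le\theta_l\le4^{-l}$. Since $v$ is a seminorm and $v(d_{j,l})\lesssim2^l$, these weights satisfy $v(f)^2\lesssim U^2=a^4\Lambda$. This proves (i).

For (ii), let $\zeta=e^{\ii z/M_l}-1$. Then $P_l(z)$ is the Taylor polynomial at $0$ of $t\mapsto(1+t\zeta)^{M_l}$, evaluated at $t=1$. Since $|1+t\zeta|\le1$ on $[0,1]$,
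\[
|P_l(z)-e^{\ii z}|\le\binom{M_l}{k_l}|\zeta|^{k_l}\le\Big(\frac{e|z|}{k_l}\Big)^{k_l}\le e^{-J}\qquad\text{if }|z|\le e^{-2}k_l.
\]
This applies to $z=uUX(d_{j,l})$ once $3e^2mK_0a\le1$. Replacing every $P_l(z)$ in (\ref{T}) by $e^{\ii z}$ therefore changes $T_j$ by at most $(1+e^{-J})^J-1\le2Je^{-J}$. Finally, $g_{j,1}+\sum_ld_{j,l}=g_{j,4^{-J}}$.
\end{proof}

To estimate a product without bias, we clone the data. Let $\zeta_{i,1},\dots,\zeta_{i,4}$ be auxiliary independent $N(0,1)$ variables with average $\bar\zeta_i$, and set $Y_i^{(k)}=Y_i+2\tau(\zeta_{i,k}-\bar\zeta_i)$. Given $X$, the four samples are independent and follow (\ref{model}) with noise level $2\tau$. With $v_*=2v(g_{j,2w})$, define
\begin{align*}
\hat A_j&=Y^{(1)}(g_{j,w})^2-4v(g_{j,w})^2,&
\hat B_j&=v_*^{2m}\He_{2m}\big(Y^{(2)}(g_{j,2w})/v_*\big),\\
\hat T_j&=\int e^{\ii Y^{(3)}(f)+2v(f)^2}\nu_j(df),&
\hat I_j&=\one\big\{\sqrt s\,|Y^{(4)}(g_{j,s})|\le R\text{ for }s\in\{w,2w,1\}\big\}.
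\end{align*}
The estimator is
\begin{equation}\label{est}
\hat C=\frac1{NG_w}\sum_{j\in\mathcal J}\hat H_j,\qquad \hat H_j=\hat A_j\big(1-U^{2m}\hat B_j\hat T_j\big)\hat I_j.
\end{equation}

\begin{theorem}\label{thm:fourier}
Suppose $3/2<r<2$. If $a$ is a sufficiently small constant depending only on $(r,A,\tau)$, then
\[
\sup_{X\in\cS}E|\hat C-C_1|\lesssim(\sqrt n\log n)^{-(1-r/2)}.
\]
\end{theorem}

\begin{remark}[Computation]
The expansion of (\ref{T}) has $\prod_lk_l=n^{o(1)}$ terms, each a one-dimensional integral. The auxiliary randomness can be removed by averaging over it, which does not increase the risk.
\end{remark}

\section{Methodology: less active jumps}\label{sec:threshold}

For $r<3/2$ it suffices to threshold at the pre-averaging scale. Fix a compactly supported $C^2$ function $f_0$ with $f_0(y)=y^2$ on $[-1,1]$. Let $L=K_2\sqrt\Lambda$ and $f(y)=L^2f_0(y/L)$, and define
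\[
\tilde C=\frac1{NG_1}\sum_{j\in\mathcal J}\Big(f\big(Y(g_{j,1})\big)-v(g_{j,1})^2\Big).
\]

\begin{theorem}\label{thm:threshold}
Suppose $1\le r<2$. If $K_2$ is a sufficiently large constant depending only on $(A,\tau)$, then
\[
\sup_{X\in\cS}E|\tilde C-C_1|\lesssim(\log n/\sqrt n)^{1-r/2}.
\]
\end{theorem}

\section{Lower bounds}

We give one lower bound for each regime in (\ref{rate}). Both are proved in Appendix \ref{app:lower}.

\subsection{L\'evy processes}

\begin{theorem}\label{thm:levy}
Suppose $1\le r<2$. There is $c>0$ such that
\[
\inf_{\hat C}\ \sup_{X\in\cS,\ X\text{ L\'evy}}P\big\{|\hat C-C_1|\ge c(\sqrt n\log n)^{-(1-r/2)}\big\}\ge\tfrac13.
\]
\end{theorem}

We use two L\'evy processes whose exponents agree up to a frequency of order $\sqrt{N\Lambda}$. The observed increments are dependent, so we exchange the increments of the two processes one at a time. Each exchange is a one-dimensional Gaussian deconvolution problem.

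\subsection{Jumps hidden in the volatility}

\begin{theorem}\label{thm:rough}
Suppose $1\le r<3/2$. There is $c>0$ such that
\[
\inf_{\hat C}\ \sup_{X\in\cS}P\big\{|\hat C-C_1|\ge c(\log n/\sqrt n)^{1-r/2}\big\}\ge\tfrac13.
\]
\end{theorem}

Here one process has jumps of size about $\sqrt{\Lambda/N}$ and the other is continuous. A jump shifts the path by a step function. If this shift had a density with respect to the recent Brownian past, then a volatility perturbation proportional to that density would reproduce the jump to first order. No such density exists in the limit, because the step has Fourier coefficients of constant size. The noise, however, damps the $j$th coefficient by $1/j$.

We therefore expand the formal density in Hermite polynomials and keep only the terms whose frequencies have product at most $\sqrt N$. The resulting perturbation of the volatility has size about $pN^{1/4}$, and the discarded terms have visible size about $pN^{-1/4}$. The first must be small, and the second must be below $N^{-1/2}$. Both requirements say that $r<3/2$. To remove the terms which are nonlinear in the perturbation, we give it a random amplitude and match moments.

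\section{Discussion}

\subsection{The critical index}
At $r=3/2$, Theorems \ref{thm:threshold} and \ref{thm:levy} place the minimax rate between $n^{-1/8}(\log n)^{-1/4}$ and $n^{-1/8}(\log n)^{1/4}$. Both arguments described in Remark \ref{rem:32} need a polynomial margin, which vanishes at this index. We do not know the exact rate there.

\subsection{The noise distribution}
The estimator (\ref{est}) uses the Gaussian law of the noise and the value of $\tau$. The lower bounds remain valid in any larger model, but we have not proved the upper bounds for an unknown noise law. The constant $a$ in our proof is very small, so (\ref{est}) identifies the optimal rate and is not proposed for practical sample sizes.

\section{Proofs}

We repeatedly use one averaging fact. If $E|Z_j|^2\le B^2$ for all $j\in\mathcal J$, and $EZ_jZ_{j'}=0$ whenever $|j-j'|>4N$, then
\begin{equation}\label{avg}
\Big\|\frac1n\sum_{j\in\mathcal J}Z_j\Big\|_2\lesssim\frac B{\sqrt N}.
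\end{equation}

\subsection{Fourier-based estimator}

\begin{proof}[Proof of Theorem \ref{thm:fourier}]
Let $Q=N^{9a}$. Choose $a$ so small that $Q\le w^{-\gamma/2}$ and that Lemma \ref{lem:scales} applies with the constant $K_0$ of Step 3, which depends only on $A$. Call a quantity \emph{negligible} if it is $O(\Lambda^Kpw^{\gamma/2})$ for some $K$. Such a quantity is $o(p/\Lambda)$. By (\ref{mw}) and $\gamma<1/4$,
\begin{equation}\label{negl}
pw^\gamma,\qquad Qw^m=Qpw^{1/4},\qquad N^{-1/2},\qquad QN^{-1/2}w^{-m-2}\qquad\text{are negligible.}
\end{equation}
Our goal is the bound $p\Lambda^{-\gamma}\asymp pU^{r-2}$. Note that $NG_w\asymp nw$. We drop the index $j$ when it is fixed.

\medskip\noindent\textbf{Step 1: The noise.}
Write $D=X(g_w)$, $\tilde D=X(g_{2w})$ and $\rho=E(\hat I\mid X)$. By independence of the clones and (\ref{deconv}),
\[
H:=E(\hat H\mid X)=D^2\big(1-(U\tilde D)^{2m}T\big)\rho.
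\]
Let $\Theta=\max_{s\in\{w,2w,1\}}\sqrt s\,|X(g_s)|$. Since $v(g_s)\lesssim s^{-1/2}$, Gaussian tail bounds give
\begin{equation}\label{rho}
1-\rho\lesssim e^{-cR^2}\ \text{ if }\Theta\le R/2,\qquad \rho\le e^{-c\Theta^2}\ \text{ if }\Theta>2R.
\end{equation}
By Lemma \ref{lem:scales}(i), $|T|\le Q$ and $|\hat T|\le Q$. Also $E(\hat A^2\mid X)\lesssim w^{-2}(1+\Theta)^4$ and $E(\hat B^2\mid X)\lesssim w^{-2m}(1+\Theta)^{4m}$. Hence
\begin{equation}\label{second}
H^2\le E(\hat H^2\mid X)\lesssim U^{4m}Q^2w^{-2m-2}(1+\Theta)^{4m+4}\rho\lesssim\Lambda^KQ^2w^{-2m-2}.
\end{equation}
The middle expression also shows that $|H|/w$ is negligible when $\Theta>2R$. Given $X$, the variables $\hat H_j$ and $\hat H_{j'}$ are independent for $|j-j'|>4N$. By (\ref{avg}), (\ref{negl}) and (\ref{second}), the quantity $E|\hat C-(NG_w)^{-1}\sum_jH_j|$ is negligible.

\medskip\noindent\textbf{Step 2: The process without its big jumps.}
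Call $x_t=\sqrt N(X_t-X_{t-})$ the \emph{size} of a jump, and call the jump \emph{big} if $|x_t|>\sqrt w$. Let $X'$ be $X$ minus the sum of its big jumps, and let $\eta=\sqrt{w/N}$. Then $X'_t=X_0+\int_0^tb'_s\,ds+M_t$, where $|b'_t|\le A\eta^{1-r}$ and $M$ is a martingale with jumps bounded by $\eta$. Its predictable variation satisfies
\[
c_t\le d\langle M\rangle_t/dt\le A\wedge(c_t+A\eta^{2-r}),\qquad \eta^{2-r}=pw^\gamma.
\]
For $w\le s\le1$, the variable $M(g_s)$ is the terminal value of a martingale with jumps bounded by $\sqrt w$ and with predictable variation $\langle M(g_s)\rangle\le5As$. Moreover,
\begin{equation}\label{drift}
|X'(g_s)-M(g_s)|\le5As\,pw^{\gamma-1/2}=o(\sqrt s).
\end{equation}
Put $D'=X'(g_w)$. Lemma \ref{lem:bernstein} gives $EM(g_w)^4\lesssim w^2$. With (\ref{drift}), this yields $ED'^4\lesssim w^2$ and $E|D'^2-M(g_w)^2|\lesssim w\cdot pw^\gamma$. The variables $M(g_{j,w})^2-\langle M(g_{j,w})\rangle$ are orthogonal for disjoint windows. Therefore (\ref{avg}), and (\ref{tiling}) with $V=\langle M\rangle$, give
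\[
E\Big|\frac1{NG_w}\sum_jD_j'^2-C_1\Big|\lesssim N^{-1/2}+pw^\gamma,
\]
which is negligible. It remains to prove, uniformly in $j$, that
\begin{equation}\label{goal}
w^{-1}E|H-D'^2|\lesssim pU^{r-2}.
\end{equation}

\medskip\noindent\textbf{Step 3: A good event.}
Let the \emph{span} be the union of the sampling intervals on which $g_1>0$, and the \emph{core} the union of those on which $g_{2w}>0$. Their lengths are at most $5/N$ and $10w/N$. Since $4w\le4^{-J}$, every $g_{4^{-l}}$ with $0\le l\le J$ equals one on the core.

Put $\omega(x)=|x|^r\wedge N^{r/2}$. For deterministic intervals $I_1,\dots,I_k$, applying the compensation formula to the latest jump time, then to the next, and so on, we get from (\ref{class})
\begin{equation}\label{comp}
E\sum_{\substack{t_1\in I_1,\dots,t_k\in I_k\\ \text{distinct}}}\ \prod_{l=1}^k\omega(x_{t_l})\le\prod_{l=1}^kAN^{r/2}|I_l|.
\end{equation}
The factor on the right is $O(p)$ for the span and $O(wp)$ for the core. A big jump has $\omega(x_t)\ge w^{r/2}$, so
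\begin{equation}\label{corejump}
P\{\text{the core contains a big jump}\}\lesssim pw^\gamma.
\end{equation}

Let $K_1=\lceil6/\gamma\rceil$. Let $\mathcal G$ be the event that the span contains at most $K_1$ big jumps and that
\[
|X'(g_{4^{-l}})|\le K_0\sqrt\Lambda\,2^{-l}\quad(0\le l\le J),\qquad |X'(g_w)|\vee|X'(g_{2w})|\le K_0\Lambda\sqrt w.
\]
By (\ref{comp}), the first requirement fails with probability $O((pw^{-r/2})^{K_1})=O(N^{-3})$, because $pw^{-r/2}\le p^{1/2}$. By Lemma \ref{lem:bernstein}, (\ref{drift}) and $w\Lambda=o(4^{-J})$, each of the others fails with probability at most $N^{-3}$ if $K_0$ is large depending on $A$. Thus $P(\mathcal G^c)\le N^{-2}$. By (\ref{second}) and $ED'^4\lesssim w^2$, the event $\mathcal G^c$ makes a negligible contribution to (\ref{goal}).

\medskip\noindent\textbf{Step 4: The bias.}
We work on $\mathcal G$, where $D'^2/w\lesssim\Lambda^2$.

\smallskip\noindent\textbf{Case 1:} The core contains no big jump. Then $D=D'$ and $|\tilde D|\le K_0\Lambda\sqrt w$, so
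\[
w^{-1}|H-D'^2|\lesssim\Lambda^2(1-\rho)+\Lambda^KQw^m.
\]
The last term is negligible. We have $\Theta\le R/2$ unless the span contains a jump with $|x_t|>R/(4K_1)$, which has probability $O(pR^{-r})$. By (\ref{rho}), this case contributes $O(\Lambda^2pR^{-r})=O(p/\Lambda)$.

\smallskip
In the remaining cases the core contains a big jump. By (\ref{corejump}), the contribution of $D'^2/w$ is negligible, so we need only bound $|H|/w$. By Step 1, we may assume that $\Theta\le2R$.

\smallskip\noindent\textbf{Case 2:} The span contains exactly one big jump, and it lies in the core. Let $x$ be its size. Since $|X(g_1)|\le2R$, we have $|x|\le3R$. The weights $d_l$ vanish on the core, so $|X(d_l)|=|X'(d_l)|\le3K_0\sqrt\Lambda\,2^{-l}$. Also $|X(g_{4^{-J}})-x|\le K_0\sqrt\Lambda\,2^{-J}$. The function $\chi$ is bounded and Lipschitz, so Lemma \ref{lem:scales}(ii) gives
\[
T=\chi(Ux)+O(\Lambda2^{-J}).
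\]
If $g_w$ vanishes at the jump, then $D=D'$ and $|H|/w\lesssim\Lambda^K$. This contributes a negligible amount, by (\ref{corejump}). Otherwise $g_{2w}$ equals one at the jump, so $\tilde D=x+O(\Lambda\sqrt w)$. Then (\ref{ideal}) gives
\[
\big|1-(U\tilde D)^{2m}T\big|\le\big|1-(1-\sinc(Ux))^m\big|+\Lambda^{-3}\lesssim\Big(1\wedge\frac1{U|x|}\Big)+\Lambda^{-3}.
\]
We have $D^2\le2x^2+2D'^2$, $\ x^2\wedge(|x|/U)\le U^{r-2}|x|^r$, and $x^2\Lambda^{-3}\lesssim\Lambda^{-2}|x|^r$. Hence
\[
|H|\lesssim U^{r-2}\omega(x)+\Lambda^2w.
\]
By (\ref{comp}) and (\ref{corejump}), this case contributes $O(pU^{r-2})$.

\smallskip\noindent\textbf{Case 3:} The span contains at least two big jumps, and at least one lies in the core. Let $x$ be the size of the largest jump in the core, and $x'$ the size of the largest other jump in the span, both in absolute value. Since $|X(g_1)|\le2R$, we have $x\le3R+K_1x'$. Both $|D|$ and $|\tilde D|$ are at most $K_0\Lambda\sqrt w+K_1x$, and also at most $2R/\sqrt w$. With $y=x\wedge x'\wedge w^{-1/2}$, it follows that $|D|\vee|\tilde D|\lesssim R(1+y)$. Since $\sqrt w\le y\le w^{-1/2}\le\sqrt N$ and $m+1-r\ge r$,
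\[
|H|\lesssim\Lambda^KQ(1+y)^{2m+2}\lesssim\Lambda^KQw^{-(m+1-r)}y^{2r}\le\Lambda^KQw^{-(m+1-r)}\omega(x)\omega(x').
\]
Apply (\ref{comp}) to the core and the span. The contribution to (\ref{goal}) is at most of order
\[
\Lambda^KQw^{-(m+1-r)}p^2=\Lambda^KQpw^{r-5/4}\le\Lambda^KQpw^{1/4},
\]
which is negligible. This proves (\ref{goal}), and with it the theorem.
\end{proof}

\subsection{Thresholding}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
Include the noise in the initial $\sigma$-field, which does not change the characteristics of $X$. Fix $j$, and put $g_t=g_{j,1}(\lceil nt\rceil)$ and $\xi_j=Y(g_{j,1})-X(g_{j,1})$. Let $Z_t=\xi_j+\sqrt N\int_0^tg_s\,dX_s$, so that $Z_1=Y(g_{j,1})$.

Let $\phi$ be a fixed $C^2$ function, bounded together with its first two derivatives. For $0\le z\le\sqrt N/L$,
\[
\big|\phi(y+zx)-\phi(y)-\phi'(y)zx\one_{\{|x|\le1\}}\big|\lesssim(\sqrt N/L)^r(|x|^r\wedge1).
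\]
The window has length at most $5/N$. So in It\^o's formula for $\phi(Z_t/L)$, the drift and the jump compensator together contribute $O(pL^{-r})$. The same holds for the process $Z'$ obtained from $Z$ by removing $\xi_j$ and the continuous martingale part. Taking $\phi(y)=1-e^{-y^2}$ gives $P\{|Z'_t|>L/3\}\lesssim pL^{-r}$. The two removed terms are sub-Gaussian with bounded variance proxy, so for large $K_2$ each exceeds $L/3$ in absolute value with probability at most $1/N$. Hence $\sup_tP\{|Z_t|>L\}\lesssim pL^{-r}$.

Now take $\phi=f_0$. Since $f''$ is bounded and equals $2$ on $[-L,L]$,
\[
f(Z_1)=f(\xi_j)+N\int_0^1g_t^2c_t\,dt+\mathcal M_j+\mathcal R_j,\qquad E|\mathcal R_j|\lesssim pL^{2-r}.
\]
Here $\mathcal M_j$ is a martingale increment over the window. Its continuous part has second moment $O(L^2)$. Its jump part has second moment $O(pL^{4-r})$, because
\[
|f(y+\sqrt Ng_tx)-f(y)|^2\lesssim L^4(\sqrt N/L)^r(|x|^r\wedge1).
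\]
The variables $f(\xi_j)-v(g_{j,1})^2$ have bounded variance and mean $O(N^{-1/2})$, and they are independent for $|j-j'|>4N$. By (\ref{avg}) and (\ref{tiling}),
\[
E|\tilde C-C_1|\lesssim pL^{2-r}+L/\sqrt N\lesssim(\Lambda/N)^\gamma,
\]
where the last step uses $\gamma\le1/2$.
\end{proof}

\appendix

\section{Lower bounds}\label{app:lower}

Let $\sigma^2=A/8$, and let $W$ be a Brownian motion. In each proof we construct $X^0,X^1\in\cS$, starting at zero, whose observations have total variation distance $o(1)$. Their integrated volatilities lie within $o(\delta)$, in probability, of two numbers a distance $\delta$ apart. By the usual reduction to testing, every estimator then has error at least $\delta/4$ with probability $1/2-o(1)$ under one of the two processes.

We also use the following identity. If $\Sigma=\mathsf L\mathsf L^\top$ is invertible, then
\begin{equation}\label{CM}
s^\top\Sigma^{-1}s=\min\{|z|^2:\mathsf Lz=s\}.
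\end{equation}

\subsection{Proof of Theorem \ref{thm:levy}}

Fix a smooth, even, compactly supported function $\psi$ equal to one on $[-1,1]$. Let $\mathsf G_0$ be the real even Schwartz function with Fourier transform $-u^2\psi(u)/2$. Put
\[
V=K_3\sqrt{N\Lambda},\qquad \delta=c_0V^{r-2},\qquad \mathsf G(x)=\delta V^3\mathsf G_0(Vx).
\]
Then $\int(\cos ux-1)\mathsf G(x)\,dx=-\delta u^2/2$ for $|u|\le V$. Also $\int|x|^r|\mathsf G(x)|\,dx\le A/2$ if $c_0$ is small.

Let $Z^0$ and $Z^1$ be L\'evy processes, independent of $W$, with triplets $(0,\delta,\mathsf G_-\,dx)$ and $(0,0,\mathsf G_+\,dx)$, where $\mathsf G_\pm$ are the positive and negative parts of $\mathsf G$. Their exponents agree on $[-V,V]$. The processes $X^k=\sigma W+Z^k$ belong to $\cS$, and their integrated volatilities differ by $\delta\asymp(N\Lambda)^{-\gamma}$.

Replace the $n$ increments of $Z^0$ by those of $Z^1$ one at a time. The $i$th increment enters the data as a multiple of the vector $s_i=(\one_{\{l\ge i\}})_{l=0}^n$. Let $\Sigma$ be the covariance of $(\sigma W_{l/n}+\tau\varepsilon_l)_l$. Write $s_i$ as a ramp which rises by $1/N$ at each of the next $N$ indices, cut off at $n$ if necessary, plus a remainder. Assign the ramp to $W$ and the remainder to the noise. By (\ref{CM}),
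\[
s_i^\top\Sigma^{-1}s_i\le\frac n{N\sigma^2}+\frac N{\tau^2}\le\frac1{v_0},\qquad v_0=\frac cN.
\]
By sufficiency in the Gaussian shift model and data processing, the $i$th replacement changes the law of the data by at most $\int|q_0-q_1|$. Here $q_k$ is the density of $Z^k_{1/n}+N(0,v_0)$. Fourier inversion gives
\[
\sup|q_0-q_1|\le\int_{|u|>V}e^{-v_0u^2/2}\,du\le n^{-3}
\]
for large $K_3$. Both densities have bounded second moment, so their mass outside $[-n,n]$ is $O(n^{-2})$. Thus $\int|q_0-q_1|\lesssim n^{-2}$, and the $n$ replacements cost $O(1/n)$ in total. \qed

\subsection{Proof of Theorem \ref{thm:rough}}

Put $\kappa=\gamma-1/4>0$, $q=\lceil16/\kappa\rceil$ and $M=\lceil8/\kappa\rceil$. For small constants $a,c_0>0$, let
\[
L=\sqrt{a\Lambda},\qquad \lambda=c_0pL^{-r}.
\]
Then $\lambda L^2\asymp(\Lambda/N)^\gamma$, and $\lambda L^2\le\Lambda N^{-1/4-\kappa}$.

\medskip\noindent\textbf{Step 1: Reduction to one block.}
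Divide the sampling intervals into $\lfloor n/(3N)\rfloor$ blocks of $3N$ intervals. Our processes will evolve independently and identically on the blocks. They follow $\sigma W$ on the last $N$ intervals of each block and after the last block. Reveal $X$ at the ends of the blocks, which can only increase the total variation distance. It then suffices to show that the squared Hellinger distance for a single block is $o(1/N)$.

Let $\xi\in\R^{2N}$ be the first $2N$ increments of a block, multiplied by $\sqrt n/\sigma$. The data of the block are a linear function of $\xi$ plus an independent nondegenerate Gaussian vector. This vector is formed from the noise and the last $N$ increments. After whitening, the data are $B\xi+Z$, where $Z$ is standard Gaussian and $B$ is a fixed matrix.

Write $S_i(u)=u_1+\dots+u_i$. To produce the shift caused by $u\in\R^{2N}$, give each of the last $N$ increments the value $S_{2N}(u)/N$ and assign the rest to the noise. The noise has variance $n\tau^2/\sigma^2$ in these units, so (\ref{CM}) gives
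\begin{equation}\label{Bnorm}
|Bu|^2\lesssim\frac1{N^2}\sum_{i=1}^{2N}S_i(u)^2+\frac1NS_{2N}(u)^2.
\end{equation}

Let $\varphi$ be the standard Gaussian measure on $\R^{2N}$. For a signed measure $\mu$ on $\R^{2N}$, let $\cK\mu$ be its image under the kernel $\xi\mapsto N(B\xi,I)$, identified with its density. Define
\[
\|\mu\|_*^2=\int\frac{(\cK\mu)^2}{\cK\varphi},\qquad \mathsf F_\mu(z)=e^{-z\cdot z/2}\int e^{z\cdot\xi}\mu(d\xi).
\]
If $\mu$ is $\varphi$ shifted by $u$, then $\mathsf F_\mu(z)=e^{u\cdot z}$. If $\mu=\He_\nu\varphi$ for a multi-index $\nu$, then $\mathsf F_\mu(z)=z^\nu$. Differentiating $\mu$ twice in a direction $u$ multiplies $\mathsf F_\mu$ by $(u\cdot z)^2$.

\medskip\noindent\textbf{Step 2: Approximating a step by a density.}
Let $e_i$ be the coordinate vectors and $v_i=\sqrt Ne_i$. Fix $i\in\{N+1,\dots,2N\}$ and $|y|\le L$. On the $N$ coordinates preceding $i$, indexed by $t=1,\dots,N$, take the orthonormal cosine basis
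\[
f_1(t)=N^{-1/2},\qquad f_{j+1}(t)=\sqrt{2/N}\cos\big(\pi j(t-\tfrac12)/N\big),\quad 1\le j<N.
\]
The partial sums of $f_{j+1}$ are $\sqrt{2/N}\,\sin(\pi jt/N)/(2\sin(\pi j/2N))$. They vanish at $t=N$ and are orthogonal for different $j$. Their squared norms are at most $N^2/(4j^2)$. By (\ref{Bnorm}),
\begin{equation}\label{diag}
\Big|B\Big(t_0v_i+\sum_{j=1}^Nt_jf_j\Big)\Big|^2\le K\Big(t_0^2+\sum_{j=1}^N\frac{t_j^2}{(j+1)^2}\Big),\qquad |B(v_{i-1}-v_i)|^2\le\frac KN.
\end{equation}
Write $yv_{i-1}=\sum_ju_jf_j$, so that $u_j^2\le2L^2$. For a multi-index $\nu$, let $\Pi(\nu)=\prod_j(j+1)^{\nu_j}$, and define
\[
h_{i,y}(\xi)=\sum_{\Pi(\nu)\le\sqrt N}\frac{u^\nu}{\nu!}\He_\nu(f_1\cdot\xi,\dots,f_N\cdot\xi).
\]
This polynomial depends only on coordinates before $i$, and it has mean one under $\varphi$. On the range of summation, $1\le(\sqrt N/\Pi(\nu))^{1+\kappa}$. By Lemma \ref{lem:hyper} and $\sum_{j\ge1}(j+1)^{-1-\kappa}\le1/\kappa$,
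\begin{equation}\label{size}
\|h_{i,y}\|_q^2\le N^{(1+\kappa)/2}\sum_\nu\frac{q^{|\nu|}u^{2\nu}}{\nu!\,\Pi(\nu)^{1+\kappa}}\le N^{(1+\kappa)/2}e^{2qL^2/\kappa}\le N^{1/2+\kappa},
\end{equation}
provided $a$ is small.

Let $\Delta_{i,y}$ be the signed measure with transform $(v_i\cdot z)^2\big(e^{yv_i\cdot z}-\mathsf F_{h_{i,y}\varphi}(z)\big)$. Split it into two parts by adding and subtracting $e^{yv_{i-1}\cdot z}$ inside the bracket. For the first part, apply Lemma \ref{lem:fock} with the vectors $v_i$ and $v_{i-1}-v_i$ and with independent coordinates of variances $K$ and $K/N$. Its squared norm is at most
\[
E\big|\zeta_1^2e^{y\zeta_1}\big|^2\,E\big|1-e^{y\zeta_2}\big|^2\lesssim e^{KL^2}L^2/N.
\]
For the second part, apply Lemma \ref{lem:fock} with the vectors $v_i,f_1,\dots,f_N$ and the diagonal bound in (\ref{diag}). Its squared norm is at most a constant times
\[
\sum_{\Pi(\nu)>\sqrt N}\frac{K^{|\nu|}u^{2\nu}}{\nu!\,\Pi(\nu)^2}\le N^{-(1-\kappa)/2}\sum_\nu\frac{K^{|\nu|}u^{2\nu}}{\nu!\,\Pi(\nu)^{1+\kappa}}\le N^{-(1-\kappa)/2}e^{2KL^2/\kappa}.
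\]
For small $a$, we conclude that
\begin{equation}\label{resid}
\|\Delta_{i,y}\|_*\lesssim N^{-1/4+\kappa/2}.
\end{equation}

\medskip\noindent\textbf{Step 3: The jump component.}
In this component, the block follows $\sigma W$ and, independently, has one jump with probability $\lambda$. The jump time is uniform over the middle $N$ intervals, and the jump equals $\pm\sigma L\sqrt{N/n}$ with a fair sign. In the natural filtration, the jump intensity is at most $2\lambda n/N$. Thus $b_t=0$, and $\int|x|^rF_t(dx)\lesssim c_0$, which is at most $A/2$ for small $c_0$.

Let $\mu_{\mathrm J}$ be the law of $\xi$ in this component. Its transform satisfies
\[
\mathsf F_{\mu_{\mathrm J}}(z)-1=\frac\lambda N\sum_{i=N+1}^{2N}\big(\cosh(Lv_i\cdot z)-1\big)=\frac\lambda N\sum_{i=N+1}^{2N}(v_i\cdot z)^2\int_{-L}^L\frac{L-|y|}2e^{yv_i\cdot z}\,dy.
\]
Define
\[
h_i=\lambda\int_{-L}^L\frac{L-|y|}2h_{i,y}\,dy,\qquad \dot\mu=\sum_{i=N+1}^{2N}h_i(\xi)(\xi_i^2-1)\,\varphi.
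\]
Since $h_i$ does not depend on $\xi_i$, the $i$th term of $\dot\mu$ has transform $N^{-1}(v_i\cdot z)^2\mathsf F_{h_i\varphi}(z)$. Therefore
\[
\mu_{\mathrm J}-\varphi-\dot\mu=\frac\lambda N\sum_i\int_{-L}^L\frac{L-|y|}2\Delta_{i,y}\,dy.
\]
By (\ref{size}) and (\ref{resid}),
\begin{equation}\label{first}
\|\mu_{\mathrm J}-\varphi-\dot\mu\|_*\lesssim\Lambda N^{-1/2-\kappa/2},\qquad \|h_i\|_q\le\Lambda N^{-\kappa/2},\qquad Eh_i=\lambda L^2/2.
\end{equation}

\medskip\noindent\textbf{Step 4: The continuous components.}
Let $\bar h_i=h_i\one_{\{|h_i|\le N^{-\kappa/4}\}}$ for $N<i\le2N$, and $\bar h_i=0$ for $i\le N$. By (\ref{first}) and Markov's inequality,
\begin{equation}\label{trunc}
E|h_i-\bar h_i|\le\|h_i\|_q^qN^{\kappa(q-1)/4}\lesssim N^{-3}.
\end{equation}
For a bounded amplitude $\theta$, let $dX=\sigma(1+\theta\bar h_i)\,dW$ on the $i$th interval. Here $\bar h_i$ is evaluated at the standardized increments $\xi^W$ of $W$, so it is known at the start of that interval. For large $n$ we have $c_t\le4\sigma^2=A/2$. Let $\mu_\theta$ be the resulting law of $\xi$.

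Then $\cK\mu_\theta$ is the average of the densities of $N(B\xi^W+\theta d,I)$, where $d=B(\bar h_i\xi^W_i)_i$. The partial sums of $(\bar h_i\xi^W_i)_i$ form a martingale. Burkholder's inequality and (\ref{Bnorm}) therefore give $E|d|^{M+1}\lesssim N^{-\kappa(M+1)/4}\le N^{-2}$. For fixed $\xi^W$, the derivative of order $M+1$ in $\theta$ of the Gaussian density has $L^1$ norm at most $\sqrt{(M+1)!}\,|d|^{M+1}$. Hence $\cK\mu_\theta$ equals its Taylor polynomial of degree $M$ in $\theta$, up to $O(N^{-2})$ in $L^1$. By Gaussian integration by parts in $\xi^W_i$, the linear coefficient is $\cK\big(\sum_i\bar h_i(\xi_i^2-1)\varphi\big)$. By (\ref{trunc}), this is within $O(N^{-2})$ of $\cK\dot\mu$ in $L^1$.

Solve the Vandermonde system $\sum_{l=0}^M\alpha_ll^k=\one_{\{k=1\}}$ for $k=0,\dots,M$, and put $\theta_0=\frac12\sum_l|\alpha_l|$. Let $\pi_0$ and $\pi_1$ be the positive and negative parts of the measure with mass $\alpha_l/\theta_0$ at $l\theta_0$. These are probability measures on $[0,M\theta_0]$, and
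\[
\int\theta^k\,(\pi_0-\pi_1)(d\theta)=\one_{\{k=1\}},\qquad k=0,\dots,M.
\]
Consequently,
\begin{equation}\label{linear}
\Big\|\int\cK\mu_\theta\,(\pi_0-\pi_1)(d\theta)-\cK\dot\mu\Big\|_{L^1}\lesssim N^{-2}.
\end{equation}

\medskip\noindent\textbf{Step 5: The two processes.}
Toss an independent fair coin for each block. On heads, $X^0$ follows $\sigma W$ and $X^1$ follows the jump component. On tails, $X^k$ follows the continuous component with an independent amplitude $\theta\sim\pi_k$. Include the coins and amplitudes in the initial $\sigma$-field. Both processes belong to $\cS$. Their block densities are
\[
p_0=\tfrac12\cK\varphi+\tfrac12\int\cK\mu_\theta\,\pi_0(d\theta),\qquad p_1=\tfrac12\cK\mu_{\mathrm J}+\tfrac12\int\cK\mu_\theta\,\pi_1(d\theta).
\]
By (\ref{first}) and (\ref{linear}), we can write $p_1-p_0=E_1+E_2$ with
\[
\int\frac{E_1^2}{\cK\varphi}\lesssim\Lambda^2N^{-1-\kappa},\qquad \int|E_2|\lesssim N^{-2}.
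\]
Since $p_0\ge\cK\varphi/2$, we have pointwise
\[
(\sqrt{p_1}-\sqrt{p_0})^2\le|p_1-p_0|\wedge\frac{(p_1-p_0)^2}{p_0}\le\frac{8E_1^2}{\cK\varphi}+2|E_2|.
\]
So the squared Hellinger distance for one block is $o(1/N)$, as required in Step 1.

It remains to compare the integrated volatilities. A block contributes
\[
\frac{\sigma^2}n\Big(3N+\sum_i(2\theta\bar h_i+\theta^2\bar h_i^2)\Big)
\]
to $C_1$, with $\theta=0$ on heads. The priors have equal second moments, and their means differ by one. By (\ref{first}) and (\ref{trunc}), the two expected values of $C_1$ differ by
\[
\delta=(1+o(1))\,\sigma^2\lambda L^2/6\asymp(\Lambda/N)^\gamma.
\]
The blocks are independent and $|\bar h_i|\le N^{-\kappa/4}$. Hence, under either process, $C_1$ has standard deviation $O(N^{-1/2-\kappa/4})=o(\delta)$. The theorem follows. \qed

\section{Auxiliary results}

\begin{lemma}[Bernstein's inequality for martingales \cite{vdG}]\label{lem:bernstein}
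Let $M$ be a martingale with $M_0=0$, jumps bounded by $\eta$, and $\langle M\rangle_1\le V$ almost surely. Then for all $t>0$,
\[
P\{|M_1|\ge t\}\le2\exp\Big(-\frac{t^2}{2(V+\eta t)}\Big).
\]
\end{lemma}

\begin{lemma}[Nelson's hypercontractive inequality \cite{Janson}]\label{lem:hyper}
If $\xi$ is a standard Gaussian vector and $q\ge2$, then every finite sum satisfies
\[
\Big\|\sum_\nu a_\nu\He_\nu(\xi)\Big\|_q^2\le\sum_\nu(q-1)^{|\nu|}a_\nu^2\,\nu!.
\]
\end{lemma}

The last lemma uses the notation of Step 1 in the proof of Theorem \ref{thm:rough}. It is a consequence of Parseval's identity for Hermite series.

\begin{lemma}\label{lem:fock}
Let $\mu$ be a finite sum of shifts of $\varphi$, each multiplied by a polynomial. Suppose that $\mathsf F_\mu(z)=\Phi(f_1\cdot z,\dots,f_k\cdot z)$, where the $f_l$ are real vectors and $\Phi$ is an entire function of exponential type. Suppose also that $|B\sum_lt_lf_l|^2\le t^\top\Gamma t$ for all $t\in\R^k$, where $\Gamma$ is real and symmetric. If $\zeta$ is a circular complex Gaussian vector with $E\zeta\zeta^*=\Gamma$, then
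\[
\|\mu\|_*^2\le E|\Phi(\zeta)|^2.
\]
\end{lemma}

\begin{proof}
The law $\cK\varphi$ is $N(0,\Sigma)$ with $\Sigma=I+BB^\top$. Multiply the data by $\Sigma^{-1/2}$, and expand the ratio $\cK\mu/\cK\varphi$ as $\sum_\nu a_\nu\He_\nu$ in these coordinates. Computing moment generating functions gives $\sum_\nu a_\nu s^\nu=\mathsf F_\mu(B^\top\Sigma^{-1/2}s)$. If $\zeta_0$ is a standard circular complex Gaussian vector, then
\[
\|\mu\|_*^2=\sum_\nu a_\nu^2\,\nu!=E\big|\mathsf F_\mu(B^\top\Sigma^{-1/2}\zeta_0)\big|^2=E|\Phi(\zeta')|^2.
\]
Here $\zeta'$ is circular Gaussian with covariance $\Gamma'=\big((Bf_l)^\top\Sigma^{-1}Bf_{l'}\big)_{l,l'}\preceq\Gamma$. Write $\zeta=\zeta'+\zeta''$, where $\zeta''$ is an independent circular Gaussian vector with covariance $\Gamma-\Gamma'$. The mean value property gives $E(\Phi(\zeta)\mid\zeta')=\Phi(\zeta')$, and Jensen's inequality completes the proof.
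\end{proof}

\end{document}
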